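\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\makeatletter
\def\paragraph{\@startsection{paragraph}{4}%
  \z@{.5\linespacing}{-\fontdimen2\font}{\normalfont\bfseries}}
\def\subsubsection{\@startsection{subsubsection}{3}%
  \z@{.5\linespacing\@plus.7\linespacing}{-.5em}{\normalfont\bfseries}}
\makeatother

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
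\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\pr}{pr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\hG}{\hat{\mathcal{G}}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\db}{\bar\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Analysis of the corner free energy of the critical Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Cardy--Peschel formula for the critical Ising model on an arbitrary lattice polygon, with free or plus boundary conditions, on every periodic isoradial graph. When the polygon is dilated by $N$, a corner of angle $\gamma$ contributes $\frac1{48}(\frac\pi\gamma-\frac\gamma\pi)\log N$ to the logarithm of the partition function. We also identify the constant term, in which the shape enters through the zeta-regularised determinant of the Laplacian, and bound the remainder by $O(N^{-1/4})$. The proof rests on a predictor--corrector construction of the Green's function of the Kac--Ward operator, adapted from the analysis of cracks in lattices.
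\end{abstract}
\maketitle

\section{Introduction}
The free energy of a large planar sample consists, to leading orders, of a term proportional to its area and a term proportional to its perimeter. Both depend on the details of the lattice. In 1988 Cardy and Peschel \cite{CP} predicted that at a critical point the next term is universal: in a polygon of size $N$, each corner of angle $\gamma$ should add
\begin{equation}\label{CP}
\frac{c}{24}\Big(\frac\pi\gamma-\frac\gamma\pi\Big)\log N
\end{equation}
to the logarithm of the partition function, where $c$ is the central charge. For rectangles, Kleban and Vassileva \cite{KV} also predicted how the constant term depends on the aspect ratio. The Ising model should have $c=\frac12$.

For the determinant of the discrete Laplacian, and hence for spanning trees and the free field, expansions of this kind are theorems. They are due to Duplantier and David \cite{DD} for rectangles and to Kenyon \cite{Ken} for rectilinear polygons, and were extended in \cite{Fin,IK,Gre} to further polygons and flat surfaces adapted to the lattice. For the Ising model, finite-size expansions are known on the torus \cite{FF,KSW}. On the rectangle there are exact transfer-matrix computations by Baxter \cite{Bax} and Hucht \cite{Huc}, and for several shapes \eqref{CP} has been confirmed numerically \cite{WIG}. We know of no proof for general polygons, or even for rectilinear ones.

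Conformal invariance of Ising correlations is by now well established \cite{Smi,CS,HS,CHI,CIM,Mah}, but two difficulties separate it from \eqref{CP}. The first is that the universal terms lie beneath a boundary term of order $N$, so the model has to be controlled up to the boundary, with errors that are summable over scales. The second is that a side of general slope is not an axis of symmetry of the lattice, and the angle between two such sides is usually an irrational multiple of $\pi$. Neither Fourier analysis nor the method of images then gives the relevant \emph{lattice Green's function}, which is the inverse of the Kac--Ward operator in the polygon.

In this paper we prove \eqref{CP} with $c=\frac12$ for every lattice polygon, and we determine the constant term. We obtain the Green's function by the method that Buze, Hudson and Ortner \cite{BHO}, building on \cite{EOS}, devised for a lattice with a crack. There, a continuum Green's function written down by conformal mapping serves as a \emph{predictor}. Its residual is estimated as a quadrature error, and the remaining \emph{corrector} is found in a discrete energy space. Our operator is of first order, so we need a different stability estimate and a boundary layer in the predictor. The resulting bound shows that a cross-ratio of four partition functions converges at a polynomial rate, and a cut-and-paste argument turns this into the full expansion.

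We work on periodic isoradial graphs, which include the square, triangular and hexagonal lattices. For free boundary conditions we allow the more general circle patterns of Lis \cite{Lis19}. In this class the Kac--Ward transition matrix is a contraction \cite{Lis14,Lis19}, and this is what provides the energy space.

\paragraph{Outline:}
Section~\ref{main} contains the results. The geometry is fixed in Section~\ref{setup}, the expansion and the cross-ratio formula are stated in Section~\ref{model}, the Green's function is treated in Section~\ref{Green}, and Section~\ref{further} covers rectangles and polygons with holes. Section~\ref{conclusion} describes what remains open. The proofs are collected in Section~\ref{proofs}.

\section{Main results}\label{main}
\subsection{Discrete geometry}\label{setup}
Let $\LL\subset\CC$ be a lattice. Consider an $\LL$-periodic side-to-side tiling of $\CC$ by convex polygons, called \emph{cells}, each of which is inscribed in a circle and contains the centre of that circle in its interior. Let $\Gamma$ be the graph whose vertices are these centres and whose edges are the segments joining the centres of adjacent cells. It is \emph{isoradial} if all circles have the same radius.

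An oriented edge $e$ runs from $o_e$ to $t_e$, has unit direction $\tau_e\in\CC$ and has reversal $-e$. It crosses one side $e^*$ of the tiling, at a right angle. Let $2\theta_e$ be the angle under which $e^*$ is seen from $o_e$, and put $n_e:=|e^*|\tau_e$. At every vertex $m$,
\begin{equation}\label{closed}
\sum_{o_e=m}\theta_e=\pi,\qquad \sum_{o_e=m}n_e=0 .
\end{equation}
The critical couplings are given by
\[
\tanh J_e=\sqrt{y_e\,y_{-e}},\qquad y_e:=\tan(\theta_e/2).
\]
On the square lattice this is the usual value $\tanh J_e=\sqrt2-1$.

A \emph{polygon} is a closed region bounded by a simple closed polygonal line. Its angles may take any values in $(0,2\pi)$. It is a \emph{lattice polygon} if its corners lie in $\LL$, and it is \emph{rational} if they lie in $\mathbb{Q}\LL$.

\subsection{Free energy of the Ising model on a polygon}\label{model}
For a bounded set $\Omega$, let $\Vc(\Omega)$ be the set of vertices whose cells are contained in $\Omega$. The partition function is
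\[
Z(\Omega):=\sum_{\sigma\in\{\pm1\}^{\Vc(\Omega)}}\exp\Big(\sum_{\{e\}}J_e\,\sigma_{o_e}\sigma_{t_e}\Big),
\]
where $\{e\}$ indicates a sum over unoriented edges. For \emph{free} boundary conditions the sum is over edges with both endpoints in $\Vc(\Omega)$. For \emph{plus} boundary conditions it is over edges with at least one endpoint in $\Vc(\Omega)$, and $\sigma=1$ off $\Vc(\Omega)$. Throughout the paper, either the boundary conditions are free, or they are plus and $\Gamma$ is isoradial.

Let $\Delta_P$ be the positive Dirichlet Laplacian of a polygon $P$ with angles $\gamma_j$, and let $\zeta_P(s)=\tr\Delta_P^{-s}$. By the heat trace expansion of \cite{vdBS}, $\zeta_P$ continues to a function that is regular at $0$. With $\log\det\Delta_P:=-\zeta_P'(0)$ one has
\begin{equation}\label{zeta}
\zeta_P(0)=\frac1{24}\sum_j\Big(\frac\pi{\gamma_j}-\frac{\gamma_j}\pi\Big),\qquad
\log\det\Delta_{NP}=\log\det\Delta_P-2\zeta_P(0)\log N .
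\end{equation}

\begin{theorem}\label{thm:main}
There are a constant $f$ and functions $b$ and $\kappa$, depending only on $\Gamma$ and on the boundary conditions, with the following property. Let $P$ be a lattice polygon with angles $\gamma_j$, whose sides, in counterclockwise order, have lengths $L_j$ and inner normals $\nu_j$. Then, as $N\to\infty$ through the integers,
\begin{equation}\label{expansion}
\begin{split}
\log Z(NP)={}&f|P|N^2+N\sum_jb(\nu_j)L_j+\frac1{48}\sum_j\Big(\frac\pi{\gamma_j}-\frac{\gamma_j}\pi\Big)\log N\\
&+\sum_j\kappa(\nu_j,\nu_{j+1})-\frac14\log\det\Delta_P+O(N^{-1/4}).
\end{split}
\end{equation}
\end{theorem}
The proof is given in Section~\ref{P-main}.

\begin{remark}
The terms containing $f$, $b$ and $\kappa$ are local. If two lattice polygons have the same area, the same total length of sides with each normal, and the same corners, then these terms cancel. The ratio of their partition functions converges to the ratio of their values of $(\det\Delta)^{-1/4}$, whatever the lattice.
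\end{remark}

We deduce Theorem~\ref{thm:main} from a statement in which the local terms cancel exactly. Call a pair of rational polygons $(A,B)$ \emph{separated} if $\dist(A\setminus B,B\setminus A)>0$, and \emph{admissible} if in addition $A\cup B$ and $A\cap B$ are polygons. For a separated pair set
\[
\mu(A,B):=\int_0^\infty\big(\tr e^{-t\Delta_{A\cup B}}+\tr e^{-t\Delta_{A\cap B}}-\tr e^{-t\Delta_A}-\tr e^{-t\Delta_B}\big)\frac{dt}t .
\]
This is the mass, under the conformally invariant Brownian loop measure \cite{LW}, of the loops in $A\cup B$ that meet both $A\setminus B$ and $B\setminus A$. The integrand is exponentially small at both ends, so that (cf.\ \cite[Section~2]{Dub})
\begin{equation}\label{mu-det}
\mu(A,B)=\log\frac{\det\Delta_A\,\det\Delta_B}{\det\Delta_{A\cup B}\,\det\Delta_{A\cap B}} .
\end{equation}

\begin{theorem}\label{thm:ratio}
For every admissible pair $(A,B)$,
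\[
\log\frac{Z(N(A\cup B))\,Z(N(A\cap B))}{Z(NA)\,Z(NB)}=\frac14\,\mu(A,B)+O(N^{-1/4}).
\]
\end{theorem}
The proof occupies Sections~\ref{P-conv} and~\ref{P-ident}. The coefficient $\frac14$ is $\frac c2$, as in the theory of conformal restriction \cite{LSW}.

\subsection{Discrete Green's function for polygonal geometry}\label{Green}
Let $\Hc$ be the real Hilbert space of square-summable functions $u$ on oriented edges with $u(e)\in\tau_e^{-1/2}\R$. Its scalar product is $\ip uv=\sum_e\overline{u(e)}v(e)$. The \emph{Kac--Ward operator} on $\Hc$ is
\[
\K:=1-\Lambda,\qquad \Lambda u(e):=\sum_{o_{e'}=t_e,\ e'\neq-e}\sqrt{y_{-e}\,y_{e'}}\;e^{i\angle(e,e')/2}\,u(e'),
\]
where $\angle(e,e')\in(-\pi,\pi)$ is the turning angle. For a finite set $E$ of edges, each taken with both orientations, let $\Hc_E$ consist of the functions supported on $E$, and let $\K_E$ be the compression of $\K$ to $\Hc_E$. The Kac--Ward formula (\cite{KW}; see \cite{CCK} for a proof) states that
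\begin{equation}\label{KW}
\det\K_E=\Big(\sum_{E'}\prod_{\{e\}\in E'}\tanh J_e\Big)^2,
\end{equation}
where $E'$ runs over the subsets of $E$ in which all degrees are even.

\begin{definition}
A \emph{discretisation} is a map $\Omega\mapsto E(\Omega)$ from subsets of $\CC$ to sets of edges which is monotone, commutes with translations by $\LL$, sends $\emptyset$ to $\emptyset$ and $\CC$ to the set of all edges, and is local. Locality means that whether $e\in E(\Omega)$ depends only on the part of $\Omega$ within a fixed distance of $e$. The \emph{lattice Green's function} $\Gc_\Omega$ is the inverse of $\K_{E(\Omega)}$, extended by zero to $\Hc$.
\end{definition}

Let $\pr_ez:=\frac12(z+\bar\tau_e\bar z)$ be the orthogonal projection onto $\tau_e^{-1/2}\R$. For a complex function $F$ on the vertices put
\[
\iota F(e):=\ell_e\,\pr_eF(o_e),\qquad \ell_e:=(|e^*|/2)^{1/2}.
\]
Each $u\in\Hc$ splits, vertex by vertex, as $u=\iota F+u^\perp$ with $u^\perp$ orthogonal to the range of $\iota$. We write $Iu\in L^2(\CC)$ for the function equal to $F(m)$ on the cell of $m$. Here $L^2(\CC)$ carries the real scalar product $\ip VF=\re\int\bar VF$. The \emph{energy} and the \emph{energy norm} are
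\[
\E(u):=\ip u{\K u},\qquad \|u\|_N^2:=\E(u)+N^{-1}\|u\|^2 .
\]
Lemma~\ref{lem:energy} shows that $\E$ is positive and behaves like a discrete Dirichlet integral.

The continuum problem that corresponds to $\K_{E(\Omega)}$ is
\begin{equation}\label{BVP}
\Dc F:=-\overline{\db F}=g\quad\text{in }\Omega,\qquad \bar F=\nu F\quad\text{on }\partial\Omega,
\end{equation}
where $\nu\in\CC$ is the inner unit normal. If $\omega$ maps the interior of $\Omega$ conformally onto the upper half-plane $\HH$, then \eqref{BVP} is solved by
\begin{equation}\label{Ghat}
\hG_\Omega\, g(z):=-\frac{\sqrt{\omega'(z)}}\pi\int_\Omega\bigg[\frac{\sqrt{\omega'(x)}\;\overline{g(x)}}{\omega(z)-\omega(x)}-\frac{i\,\overline{\sqrt{\omega'(x)}}\;g(x)}{\omega(z)-\overline{\omega(x)}}\bigg]\,dx .
\end{equation}
We extend $\hG_\Omega\, g$ by zero. Then $\hG_\Omega$ is a bounded operator on $L^2(\CC)$ (Lemma~\ref{lem:cont}), and by scaling the norm of $\hG_{NP}$ is proportional to $N$.

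\begin{theorem}\label{thm:G}
Fix a discretisation and a rational polygon $P$ with largest angle $\gamma_*$. Let $\alpha\in(0,\frac14)$ satisfy $(1-2\alpha)\gamma_*<\pi$. For large $N$, and with $E=E(NP)$, the Green's function $\Gc_{NP}$ exists, and
\begin{gather}
\|u\|_N\lesssim\sup_{0\ne v\in\Hc_E}\frac{\ip v{\K u}}{\|v\|_N}\qquad\text{for all }u\in\Hc_E,\label{stab}\\
\big\|I\,\Gc_{NP}\,I^*-\hG_{NP}\big\|_{L^2\to L^2}\lesssim N^{1/2+\alpha}.\label{Gerr}
\end{gather}
\end{theorem}
The proof is given in Section~\ref{P-G}. A suitable $\alpha$ exists because $\gamma_*<2\pi$. Following \cite{BHO}, we write $\Gc_{NP}I^*g$ as a predictor built from \eqref{Ghat} plus a corrector, and we bound the corrector by testing the residual of the predictor against the energy space.

\begin{remark}
The boundary condition in \eqref{BVP} is Smirnov's \cite{Smi}, and the kernel in \eqref{Ghat} is the continuum fermionic observable of \cite{HS}. The entries of $\Gc_\Omega$ are discrete fermionic observables \cite{Lis14b,CCK}, and the convergence of such observables away from the boundary is known \cite{CS,HS}. For the basic FK observable a polynomial rate is also known \cite{Che}. What we need, and what \eqref{Gerr} supplies, is a rate in operator norm that includes the sides and the corners.
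\end{remark}

\subsection{Rectangles and polygons with holes}\label{further}
Theorem~\ref{thm:main} contains the prediction of \cite{KV}. Let $\eta$ be Dedekind's function.

\begin{corollary}
Let $Z_{p,q}$ be the critical partition function of a $p\times q$ block of the square lattice, with free or plus boundary conditions. There are constants $f,b_0,\kappa_0$ such that for all fixed integers $p,q\ge1$,
\[
\log Z_{pN,qN}=fpqN^2+b_0(p+q)N+\tfrac18\log(qN)-\tfrac14\log\eta(ip/q)+\kappa_0+O(N^{-1/4}).
\]
\end{corollary}
\begin{proof}
The determinant of a $p\times q$ rectangle is a constant multiple of $q^{-1/2}\eta(ip/q)$ \cite{DD}. Insert this in \eqref{expansion} and use $Z_{p,q}=Z_{q,p}$.
\end{proof}

A \emph{lattice polygon with holes} is obtained from a lattice polygon by deleting the interiors of finitely many disjoint lattice polygons contained in its interior. We order the sides of each boundary component so that the domain lies on their left. Formula \eqref{zeta} remains valid.

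\begin{theorem}\label{thm:holes}
For free boundary conditions, $f$, $b$ and $\kappa$ can be chosen so that \eqref{expansion} also holds for every lattice polygon with holes $P$, after a constant $H(P)$ is added to the right-hand side. This constant does not depend on $\Gamma$ and is invariant under dilations of $P$.
\end{theorem}
The proof is given in Section~\ref{P-holes}.

\section{Conclusion and discussion}\label{conclusion}
We have obtained the free energy of the critical Ising model on lattice polygons down to the constant term, with no restriction on the slopes of the sides. Several natural extensions are not proved here.

\paragraph{Mixed boundary conditions:}
A point where the boundary condition changes should contribute a further multiple of $\log N$. Such partition functions are not of the form \eqref{KW} for a discretisation in our sense, and they would require pointwise information near the boundary.

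\paragraph{Slits:}
The tip of a crack is a corner with $\gamma=2\pi$, for which \eqref{CP} gives $-\frac1{32}\log N$. We have excluded this case. It would need $\alpha>\frac14$ in Theorem~\ref{thm:G} and a discretisation that decouples the two faces of the slit.

\paragraph{General periodic couplings:}
We expect \eqref{expansion} for every critical periodic planar ferromagnet, drawn in the embedding of \cite{Che}. The missing ingredient is the positivity in Lemma~\ref{lem:energy}.

\paragraph{The local terms and the remainder:}
The proof shows that $b$ and $\kappa$ exist but gives no closed formula for them. They are also not unique, since for instance $\sum_j\nu_jL_j=0$. We do not expect the exponent $\frac14$ in the remainder to be optimal.

\section{Proofs}\label{proofs}
\subsection{Preliminaries}
Constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $\Gamma$, the discretisation, the polygons, the cut-off functions and $\alpha$, but not on $N$. Unmarked norms are $\ell^2$ or $L^2$ norms. For a function $F$ on the vertices we write
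\[
D_eF:=F(t_e)-F(o_e),\qquad F_e:=\tfrac12\big(F(t_e)+F(o_e)\big).
\]
A real function $\chi$ acts on $\Hc$ by $\chi u(e):=\chi(o_e)u(e)$, so that
\begin{equation}\label{comm}
[\K,\chi]u(e)=-D_e\chi\;\Lambda u(e).
\end{equation}
We also put $u^\dagger(e):=i\,u(-e)$. This operation preserves $\Hc$ and each $\Hc_E$. The eigenvalue computation in the first lemma is due to Lis \cite{Lis14,Lis19}.

\begin{lemma}\label{lem:energy}
For $u=\iota F+u^\perp\in\Hc$,
\begin{gather}
\Lambda\iota F(e)=\ell_e\pr_eF(t_e),\qquad \K\iota F(e)=-\ell_e\pr_eD_eF,\label{Kiota}\\
\E(u)=\tfrac12\|\K u\|^2+\tfrac12\big(\|u^\perp\|^2-\|\Lambda u^\perp\|^2\big)\asymp\|DF\|^2+\|u^\perp\|^2,\label{energy}\\
\ip{u^\dagger}{\K u}=0.\label{skew}
\end{gather}
The bracket in \eqref{energy} is a sum of non-negative terms, one for each vertex.
\end{lemma}
\begin{proof}
Let $e_1,\dots,e_q$ be the edges leaving a vertex, with directions $e^{i\vartheta_j}$ and $\vartheta_1<\dots<\vartheta_q<\vartheta_1+2\pi$. Then $\vartheta_{j+1}-\vartheta_j=\theta_j+\theta_{j+1}$, and $\Lambda u(-e_j)=\sum_k\mathsf M_{jk}u(e_k)$ for the Hermitian matrix
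\[
\mathsf M_{jk}=-i\sgn(k-j)\sqrt{y_jy_k}\;e^{i(\vartheta_k-\vartheta_j)/2}.
\]
Given $x\in\CC^q$, put $c_k=\sqrt{y_k}\,e^{i\vartheta_k/2}x_k$ and $s_j=\sum_{k>j}c_k-\sum_{k\le j}c_k$. Then $s_q=-s_0$ and $s_{j-1}-s_j=2c_j$. The equation $\mathsf Mx=\lambda x$ becomes $(\lambda-iy_j)s_j=(\lambda+iy_j)s_{j-1}$. Hence the non-zero eigenvalues are simple, and they are characterised by
\[
\sum_j2\arctan(y_j/|\lambda|)\in\{\pi,3\pi,5\pi,\dots\}.
\]
By \eqref{closed}, $\pm1$ are eigenvalues and all others lie in $(-1,1)$. Taking $s_j=e^{\pm i(\vartheta_j+\theta_j)/2}$ shows that the eigenvectors for $1$ and $-1$ are proportional to $\sqrt{\sin\theta_j}$ and $\sqrt{\sin\theta_j}\,e^{-i\vartheta_j}$, that is, to $\ell_{e_j}$ and $\ell_{e_j}\bar\tau_{e_j}$. This proves \eqref{Kiota}. It also shows that, at each vertex, $\mathsf M$ preserves the orthogonal splitting of $u$, is isometric on the first part and is a strict contraction on the second.

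The identity in \eqref{energy} now follows from $2\ip u{\K u}=\|\K u\|^2+\|u\|^2-\|\Lambda u\|^2$, and the bracket is comparable to $\|u^\perp\|^2$. Since $\pr_e$ and $\pr_{-e}$ project onto orthogonal lines, $\|\K\iota F\|^2=\sum_{\{e\}}\ell_e^2|D_eF|^2$. This gives the equivalence in \eqref{energy}. Finally, $\sum_e\overline{u(-e)}\,\K u(e)$ is real because each $\mathsf M$ is Hermitian. The real number $\ip{u^\dagger}{\K u}$ is $-i$ times this sum, so it vanishes.
\end{proof}

For $F\in L^2(\CC)$ let $\Sc F\in\Hc$ be obtained by averaging $F$ over each cell and applying $\iota$. The next lemma is the quadrature estimate. It expresses the fact that $\K$ is an upwind finite volume scheme for $\Dc$.

\begin{lemma}\label{lem:quad}
Let $u,v\in\Hc$, let $F\in H^1(\CC)$ and let $\chi$ be real and Lipschitz. Then
\begin{align}
\E(\Sc F)^{1/2}+\|I\Sc F-F\|&\lesssim\|\nabla F\|,\label{q0}\\
|\ip v{\K\Sc F}-\ip{Iv}{\Dc F}|&\lesssim\|\nabla F\|\,\E(v)^{1/2},\label{q1}\\
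|\ip v{[\K,\chi]u}-\ip{Iv}{[\Dc,\chi]Iu}|&\lesssim\|\nabla\chi\|_\infty\big(\|u\|\,\E(v)^{1/2}+\|v\|\,\E(u)^{1/2}\big).\label{q2}
\end{align}
\end{lemma}
\begin{proof}
Estimate \eqref{q0} is the Poincar\'e inequality on single cells and on pairs of adjacent cells. For the other two we may assume that $v=\iota V+v^\perp$ has finite support.

Let $W$ be a finitely supported function on the vertices, regarded as constant on cells. Let $h\in H^1_{\rm loc}$ have mean $h_{e^*}$ on $e^*$, and assign any values to $h$ at the vertices. The divergence theorem on each cell gives $\int W\db h=-\frac12\sum_{\{e\}}n_eD_eW\,h_{e^*}$. By \eqref{closed}, $\sum_{\{e\}}n_eD_e(Wh)=0$. Therefore
\begin{equation}\label{FV}
\int W\db h-\frac12\sum_{\{e\}}n_eW_e\,D_eh=\frac12\sum_{\{e\}}n_e\,D_eW\,(h_e-h_{e^*}).
\end{equation}

Give $F$ its cell averages as vertex values. We use \eqref{Kiota}, pair $e$ with $-e$, and note that $(\pr_e-\pr_{-e})z=\bar\tau_e\bar z$. This yields
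\[
\ip{\iota V}{\K\Sc F}=-\frac12\re\sum_{\{e\}}n_eV_e\,D_eF+\frac12\re\sum_{\{e\}}\ell_e^2\,\overline{D_eV}\,D_eF .
\]
On the other hand $\ip{Iv}{\Dc F}=-\re\int V\db F$. By the trace and Poincar\'e inequalities, $\sum|F_e-F_{e^*}|^2\lesssim\|\nabla F\|^2$. So \eqref{FV} bounds the difference of the two expressions by $C\|DV\|\|\nabla F\|$. The contribution of $v^\perp$ is at most $C\|v^\perp\|\|\nabla F\|$, and \eqref{q1} follows from \eqref{energy}.

Let $u=\iota U+u^\perp$. By \eqref{comm}, \eqref{Kiota} and the same pairing, $\ip v{[\K,\chi]u}$ equals $-\frac12\re\sum_{\{e\}}n_e(VU)_eD_e\chi$ up to an error bounded by the right-hand side of \eqref{q2}. Since $\ip{Iv}{[\Dc,\chi]Iu}=-\re\int VU\db\chi$, we conclude by \eqref{FV} with $W=VU$ and $h=\chi$.
\end{proof}

In the next two lemmas $\Omega=NP$, the distance to the nearest corner of $\Omega$ is denoted by $\rho$, and $d:=1+\dist(\cdot,\partial\Omega)$.

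\begin{lemma}\label{lem:hardy}
For large $N$ and all $v\in\Hc_{E(\Omega)}$ we have $\|v/d\|+\|Iv/d\|\lesssim\E(v)^{1/2}$.
\end{lemma}
\begin{proof}
Write $v=\iota V+v^\perp$, and interpolate $V$ linearly on a periodic triangulation of the faces of $\Gamma$. The interpolant has Dirichlet integral at most $C\|DV\|^2$ and is supported in a neighbourhood $\Omega'$ of $\Omega$ of fixed width. For large $N$, the set $\Omega'$ is simply connected and $\dist(\cdot,\partial\Omega')\lesssim d$ on it. Now apply \eqref{energy} and Hardy's inequality $\|h/\dist(\cdot,\partial\Omega')\|\le4\|\nabla h\|$, which holds on $H^1_0$ of every simply connected planar domain \cite{Anc}.
\end{proof}

\begin{lemma}\label{lem:cont}
The operator $\hG_\Omega$ does not depend on the choice of $\omega$. For $\alpha$ as in Theorem~\ref{thm:G}, the function $F=\hG_\Omega\, g$ solves \eqref{BVP} and satisfies
\[
\|\rho^\alpha\nabla F\|_{L^2(\Omega)}+\|\rho^{\alpha-1}F\|_{L^2(\Omega)}\lesssim N^\alpha\|g\| .
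\]
\end{lemma}
\begin{proof}
By scaling and density we may take $N=1$ and $g$ smooth and supported in the interior. The boundary condition says that $F^2\nu\ge0$. It is therefore preserved by the substitution $F=\sqrt{\varphi'}\,\tilde F\circ\varphi$ for conformal $\varphi$. Let $\varphi$ map onto the unit disc, let $\tilde g=\db\tilde F$, and let $U$ be the Cauchy transform of $\tilde g$. Then
\begin{equation}\label{disc}
\tilde F(z)=U(z)-z^{-1}\,\overline{U(1/\bar z)} .
\end{equation}
Indeed, both sides are smooth on the closed disc and satisfy the boundary condition. Their difference $h$ is holomorphic, so $\oint h^2dz=0$, and $h^2\nu\ge0$ forces $h=0$. In particular $F$ does not depend on $\omega$.

Let $z_j$ be the images of the corners and $\tilde\rho=\min_j|z-z_j|$. By the Schwarz--Christoffel formula, $|\varphi''/\varphi'|\lesssim1/\rho$ and $\rho|\varphi'|\asymp\tilde\rho$, and
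\[
\rho^{2\alpha}|\varphi'|\asymp w:=\prod_j\min(1,|z-z_j|)^{p_j},\qquad p_j:=1-(1-2\alpha)\gamma_j/\pi\in(0,1).
\]
After a change of variables it is thus enough to show that
\[
\int_{|z|<1}w\big(|\nabla\tilde F|^2+\tilde\rho^{-2}|\tilde F|^2\big)\lesssim\int w|\tilde g|^2 .
\]
The weight $w$ belongs to the Muckenhoupt class $A_2$, so the Beurling transform is bounded on $L^2(w)$ \cite[Chapter~V]{Ste}. Hence $\int_\CC w|\nabla U|^2\lesssim\int w|\tilde g|^2$. For $|z|\ge\frac32$ we have $|zU(z)|^2\lesssim\|\tilde g\|_{L^1}^2\lesssim\int w|\tilde g|^2$. The Poincar\'e inequality away from the $z_j$, and Hardy's inequality near them, which applies because $p_j>0$, then bound $\int_{|z|<2}w\tilde\rho^{-2}|U|^2$ in the same way. The claim follows from \eqref{disc}.
\end{proof}

\subsection{Proofs for the free energy}
In this section we take Theorem~\ref{thm:G} for granted.

\subsubsection{Proof of Theorem \ref{thm:ratio}: convergence of the cross-ratio}\label{P-conv}
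Let $(A,B)$ be a separated pair, and fix a discretisation. Near any given edge, one of $NA$ and $NB$ contains the other when $N$ is large. Hence $E(\cdot)$ and $\Vc(\cdot)$ take the union and the intersection of $NA$ and $NB$ to the corresponding union and intersection. Put
\[
\Rc_N(A,B):=\frac{\det\K_{E(N(A\cup B))}\,\det\K_{E(N(A\cap B))}}{\det\K_{E(NA)}\,\det\K_{E(NB)}} .
\]

For free boundary conditions let $E(\Omega)$ consist of the edges with both endpoints in $\Vc(\Omega)$. The high-temperature expansion and \eqref{KW} give
\[
Z(\Omega)=2^{|\Vc(\Omega)|}\prod_{\{e\}\in E(\Omega)}\cosh J_e\;(\det\K_{E(\Omega)})^{1/2}.
\]
For plus boundary conditions we use the dual graph. It is isoradial with angles $\frac\pi2-\theta_e$, and $\tan(\frac\pi4-\frac{\theta_e}2)=e^{-2J_e}$. Let $E(\Omega)$ consist of the sides of the cells contained in $\Omega$. If $\Omega$ is a polygon, its complement is open and connected, so the vertices outside $\Vc(\Omega)$ form a connected subgraph. Spin configurations therefore correspond bijectively to even subsets of $E(\Omega)$, and $Z(\Omega)=\prod e^{J_e}\,(\det\K_{E(\Omega)})^{1/2}$.

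In both cases the prefactors cancel in the cross-ratio of Theorem~\ref{thm:ratio}, which thus equals $\Rc_N(A,B)^{1/2}$. We have to show that $\Rc_N=e^{\mu/2}+O(N^{-1/4})$.

Choose real $\chi_1,\chi_2\in C_c^\infty(\CC)$ with disjoint supports, such that $\chi_1=1$ near the closure of $A\setminus B$ and $\chi_2=1$ near the closure of $B\setminus A$. At scale $N$ all cut-offs are understood to be dilated by $N$. We write $C_j:=[\K,\chi_j]$ and $\hat C_j:=[\Dc,\chi_j]$.

\begin{lemma}\label{lem:det}
For large $N$ we have $\Rc_N(A,B)=\det(1-\Gc_{NA}C_2\,\Gc_{NB}C_1)$.
\end{lemma}
\begin{proof}
Let $E_A=E(NA)$ and $E_B=E(NB)$. Consider on $\Hc_{E_A}\oplus\Hc_{E_B}$ the map
\[
(u,u')\mapsto\big((\K u+C_2u')|_{E_A},\ (\K u'+C_1u)|_{E_B}\big).
\]
Its determinant is $\det\K_{E_A}\det\K_{E_B}\det(1-\Gc_{NA}C_2\Gc_{NB}C_1)$. Put $v=u+\chi_2u'$ and $v'=u'+\chi_1u$. These functions agree off $E_A\cap E_B$. Since $\chi_1\K\chi_2=\chi_2\K\chi_1=0$, the two components of the map are $\K v-\chi_2\K v'$ and $\K v'-\chi_1\K v$.

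Because $\chi_1\chi_2=0$, the change of variables from $(u,u')$ to $(v|_{E_A},v'|_{E_B})$ has determinant one, and so does the row operation that removes $\chi_2\K v'$ and $\chi_1\K v$. Label $E_A\setminus E_B$, $E_A\cap E_B$ and $E_B\setminus E_A$ by $1$, $0$ and $2$. We are left with the matrix
\[
\begin{pmatrix}
\K_{11}&\K_{10}&0&0\\
\K_{01}&\K_{00}&0&\K_{02}\\
\K_{01}&0&\K_{00}&\K_{02}\\
0&0&\K_{20}&\K_{22}
\end{pmatrix}.
\]
Subtract the third row from the second, and then add the second column to the third. The determinant is seen to be $\det\K_{E_A\cap E_B}\det\K_{E_A\cup E_B}$.
\end{proof}

To pass to the limit in this determinant we need bounds on the singular values $s_k$.

\begin{lemma}\label{lem:sv}
Let $P$ be a rational polygon, and let $\psi,\psi_0\in C_c^\infty(\CC)$ be real with disjoint supports. Then $s_k(\psi_0\Gc_{NP}\psi)\le C_pNk^{-p}$ for every $p$.
\end{lemma}
\begin{proof}
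Subdivide a fixed triangulation of $P$ uniformly to mesh size $h$. Replace $F=\hG_Pg$ by zero on the triangles that touch a corner, and by its mean on each of the others. By Lemma~\ref{lem:cont} the error is at most $Ch^{1-\alpha}\|g\|$. The approximation has rank $O(h^{-2})$, so $s_k(\hG_{NP})=Ns_k(\hG_P)\lesssim Nk^{-3/8}$.

Write $\Gc=\Gc_{NP}$. The operator $1-\Sc I$ is the orthogonal projection $u\mapsto u^\perp$. By \eqref{stab} and \eqref{energy}, both $(1-\Sc I)\Gc$ and $\Gc(1-\Sc I)$ have norm $O(N^{1/2})$. Together with \eqref{Gerr} this gives $\|\Gc-\Sc\hG_{NP}\Sc^*\|\lesssim N^{3/4}$. Since $\Gc$ has rank $O(N^2)$, it follows that $s_k(\Gc)\lesssim Nk^{-1/8}$.

Choose further cut-offs $\psi_1,\dots,\psi_q$, each equal to one near the support of the previous one, and all vanishing on $\supp\psi$. Then
\[
\psi_j\Gc\psi=[\psi_j,\Gc]\psi=\Gc[\K,\psi_j]\;\psi_{j+1}\Gc\psi,\qquad \|[\K,\psi_j]\|\lesssim N^{-1}.
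\]
Iterating $q$ times gives $s_k(\psi_0\Gc\psi)\lesssim Nk^{-q/8}$.
\end{proof}

\begin{prop}\label{prop:conv}
For every separated pair the operator $\hat T:=\hG_A\hat C_2\,\hG_B\hat C_1$ is of trace class, and
\[
\Rc_N(A,B)=\Rc(A,B)+O(N^{-1/4}),\qquad \Rc(A,B):=\det(1-\hat T).
\]
\end{prop}
\begin{proof}
Suppose that two operators $T,T'$ on a Hilbert space satisfy $s_k\le C_pk^{-p}$ for some $p>1$, and that $\|T-T'\|\le\varepsilon\le1$. Then $\|T-T'\|_1\lesssim\sum_k\min(\varepsilon,k^{-p})\lesssim\varepsilon^{1-1/p}$. The determinant is Lipschitz on bounded sets of trace-class operators \cite[Chapter~3]{Sim}, so
\begin{equation}\label{detpert}
|\det(1-T)-\det(1-T')|\lesssim\varepsilon^{1-1/p}.
\end{equation}

Let $\Xc$ be $\Hc$ with the norm $\|\cdot\|_N$. The embeddings $\Xc\to\Hc\to\Xc^*$ have norms at most $N^{1/2}$, and by \eqref{stab} the Green's functions are uniformly bounded from $\Xc^*$ to $\Xc$. Put $C_j':=I^*\hat C_jI$. Both $C_j$ and $C_j'$ have norm $O(N^{-1})$ on $\Hc$, and \eqref{q2} gives $\|C_j-C_j'\|_{\Xc\to\Xc^*}\lesssim N^{-1/2}$. Therefore the operators
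\[
T=\Gc_{NA}C_2\,\Gc_{NB}C_1,\qquad T'=\Gc_{NA}C_2'\,\Gc_{NB}C_1'
\]
on $\Xc$ differ by $O(N^{-1/2})$. In both we may replace $\Gc_{NB}$ by $\psi_0\Gc_{NB}\psi$, where $\psi_0$ and $\psi$ have disjoint supports and equal one near $\supp\chi_2$ and $\supp\chi_1$ respectively. By Lemma~\ref{lem:sv}, both satisfy $s_k\le C_pk^{-p}$ for every $p$.

By cyclicity, $\det(1-T')=\det(1-T'')$ for the operator
\[
T''=(I\Gc_{NA}I^*)\hat C_2(I\Gc_{NB}I^*)\hat C_1
\]
on $L^2(\CC)$, which obeys the same singular value bounds. Conjugate $T''$ by the unitary dilation by $N$. By \eqref{Gerr}, the result differs from $\hat T$ by $O(N^{\alpha-1/2})$ in norm, for some $\alpha<\frac14$. Thus $\hat T$ inherits the bounds. It remains to apply \eqref{detpert} twice, with $p$ large.
\end{proof}

The limit $\Rc(A,B)$ does not involve $\Gamma$. It does not depend on $\chi_1$ and $\chi_2$ either, since $\Rc_N$ does not.

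\subsubsection{Proof of Theorem \ref{thm:ratio}: identification of the limit}\label{P-ident}
We first treat the case in which $A\setminus B$ and $B\setminus A$ are conformally small.

\begin{lemma}\label{lem:small}
Let $(A,B)$ be admissible. Suppose that $A\setminus B$ and $B\setminus A$ are triangles, up to their boundaries, and that a conformal map $\omega$ from $A\cup B$ onto $\HH$ sends them to sets $U_1\subset\{|z|\le r\}$ and $U_2\subset\{|z|\ge1/r\}$. If $r$ is smaller than an absolute constant, then $\Rc(A,B)>0$ and
\[
\log\Rc(A,B)=\tfrac12\,\mu(A,B)\,(1+O(r)),
\]
with an absolute implied constant.
\end{lemma}
\begin{proof}
Let $a_1,a_2\le r^2$ be the half-plane capacities of $U_1$ and $-1/U_2$. By the standard estimates for hulls \cite[Section~3.4]{Law}, there are conformal maps $\omega_B$ from $\HH\setminus U_1$ and $\omega_A$ from $\HH\setminus U_2$ onto $\HH$ which, extended by reflection, satisfy
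\begin{align*}
\omega_B(z)&=z+a_1z^{-1}+O(ra_1|z|^{-2})&&\text{for }|z|\ge\tfrac14,\\
\omega_A(z)&=z-a_2z^3+O(ra_2)&&\text{for }|z|\le4.
\end{align*}
Define $k_A$ and $\delta_A$, and likewise $k_B$ and $\delta_B$, by
\[
k_A(z,x)=\frac{\sqrt{\omega_A'(z)}\sqrt{\omega_A'(x)}}{\omega_A(z)-\omega_A(x)}=\frac1{z-x}+\delta_A(z,x).
\]
For $|x|=\frac12$ and $|z|=2$, expansion gives
\begin{equation}\label{deltas}
\delta_A(x,z)=\frac{a_2}2(z-x)+O(ra_2),\qquad \delta_B(z,x)=-\frac{a_1}2\,\frac{z-x}{z^2x^2}+O(ra_1).
\end{equation}

On $A\cup B$ take $\chi_1$ and $\chi_2$ to be functions of $|\omega|$ that vary only on thin half-annuli near $|\omega|=\frac12$ and $|\omega|=2$, chosen to contain no corner. The function $\hG_B\hat C_1F$ is the solution of $\db h=F\db\chi_1$ in $B$ given by \eqref{Ghat}. Transplant all functions to $\HH$ by $F=\sqrt{\omega'}\,\tilde F\circ\omega$, multiply by $e^{i\pi/4}$, and extend by Schwarz reflection. By \eqref{Ghat}, the operator $\hG_B\hat C_1$ becomes
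\[
F\mapsto\frac1\pi\int_\CC k_B(\cdot,x)F(x)\,\db\chi_1(x)\,dx,
\]
and similarly for $\hG_A\hat C_2$. Real traces on the reflection-symmetric functions equal complex traces on all functions. For $h$ holomorphic on the relevant annulus, $\frac1\pi\int h\,\db\chi_j=\frac{(-1)^j}{2\pi i}\oint h$. Hence, with $|x_j|=\frac12$ and $|z_j|=2$,
\[
\tr\hat T^n=\frac{(-1)^n}{(2\pi i)^{2n}}\oint\!\cdots\!\oint\prod_{j\in\Z/n\Z}k_A(x_j,z_j)\,k_B(z_j,x_{j+1})\,dx_j\,dz_j .
\]

The function $k_B(\cdot,x_{j+1})$ is holomorphic for $|z|\ge2$ and vanishes at infinity. By Cauchy's theorem in $z_j$ we may therefore replace each $k_A$ by $\delta_A$. The function $\delta_A(\cdot,z_j)$ is holomorphic for $|x|\le\frac12$, so we may then replace each $k_B$ by $\delta_B$. Now \eqref{deltas} gives $|\tr\hat T^n|\le(Ca_1a_2)^n$ and $\tr\hat T=-\frac12a_1a_2(1+O(r))$. Thus
\[
\log\Rc(A,B)=-\sum_{n\ge1}\frac1n\tr\hat T^n=\frac12a_1a_2\,(1+O(r)).
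\]

We turn to $\mu$. Let $h_j(z,\cdot)$ be the hitting distribution of $U_j$ for Brownian motion started at $z$ and killed on $\R$. Decomposing a loop into its crossings between $U_1$ and $U_2$ gives \cite[Section~2]{Dub}
\[
\mu(A,B)=\sum_{n\ge1}\frac1n\int\prod_{j\in\Z/n\Z}h_2(x_j,dz_j)\,h_1(z_j,dx_{j+1}),\qquad x_j\in\partial U_1,\ z_j\in\partial U_2 .
\]
(For the estimate below this is needed only for smooth hulls, by monotonicity of $\mu$ and continuity of capacity.) A positive harmonic function on a half-disc of radius $1/r$ that vanishes on the diameter is a constant times $(1+O(r))\im x$ for $|x|\le r$. So there are measures $m_1,m_2$ with
\[
h_2(x,dz)=(1+O(r))\,\im x\;m_2(dz),\qquad h_1(z,dx)=(1+O(r))\,\im(-1/z)\;m_1(dx).
\]
Here $m_1=\lim_{y\to\infty}y\,h_1(iy,\cdot)$, so $\int\im x\,m_1(dx)=a_1$ by the probabilistic formula for half-plane capacity. In the same way $\int\im(-1/z)\,m_2(dz)=a_2$. The $n$-th integral is therefore $(a_1a_2(1+O(r)))^n$, and $\mu(A,B)=a_1a_2(1+O(r))$.
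\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ratio}]
We may assume that neither polygon contains the other. Triangulate $A\cup B$ by rational triangles of diameter at most $h$, so that $A$ and $B$ are unions of triangles.

We claim that there is a chain of polygons $A\cap B=A_0\subset\dots\subset A_p=A$ in which each step attaches one triangle along one or two of its sides. Suppose that $A_i\neq A$, and consider the remaining triangles of $A$ that share a side with $A_i$. If such a triangle meets $A_i$ in anything other than one or two sides, then together with $A_i$ it encloses a hole, which lies in $A$. Inside the hole is another triangle sharing a side with $A_i$, and if that one fails too, it encloses a smaller hole. This process ends, which proves the claim. Choose a chain $A\cap B=B_0\subset\dots\subset B_q=B$ in the same way.

The triangles added in the two chains are at distance at least $d_0:=\dist(A\setminus B,B\setminus A)$ from each other. Hence all sets $\Omega_{ij}=A_i\cup B_j$ are polygons, and the pairs $(\Omega_{i,j-1},\Omega_{i-1,j})$ are admissible. The quantities $\Rc_N$ and $\mu$ telescope, so Proposition~\ref{prop:conv} gives
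\[
\Rc(A,B)=\prod_{i,j}\Rc(\Omega_{i,j-1},\Omega_{i-1,j}),\qquad \mu(A,B)=\sum_{i,j}\mu(\Omega_{i,j-1},\Omega_{i-1,j}).
\]

Each of the two triangles by which $\Omega_{i,j-1}$ and $\Omega_{i-1,j}$ differ has a side on $\partial\Omega_{ij}$. Map $\Omega_{ij}$ onto $\HH$ so that points of these sides go to $0$ and $\infty$, and scale so that $\sup_{U_1}|z|=r$ and $\inf_{U_2}|z|=1/r$. The extremal distance between the triangles is at least $\frac1{2\pi}\log(d_0/h)$. By reflection and Teichm\"uller's modulus theorem, it is also bounded above by an increasing function of $1/r$. Thus $r\to0$ as $h\to0$, uniformly in $i$ and $j$. Since $\mu\ge0$, summing Lemma~\ref{lem:small} over $i,j$ and letting $h\to0$ gives $\log\Rc(A,B)=\frac12\mu(A,B)$. Proposition~\ref{prop:conv} completes the proof.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:main}}\label{P-main}
For a polygon $\Omega$ put
\[
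\Phi(\Omega):=\log Z(\Omega)+\tfrac14\log\det\Delta_\Omega .
\]
Extend $\Phi$ additively to disjoint unions, and by zero to sets with empty interior. It is invariant under $\LL$. By Theorem~\ref{thm:ratio}, by \eqref{mu-det} and by the scale invariance of $\mu$, every admissible pair satisfies
\begin{equation}\label{additive}
\Phi(N(A\cup B))=\Phi(NA)+\Phi(NB)-\Phi(N(A\cap B))+O(N^{-1/4}).
\end{equation}
We show that these two properties force $\Phi$ to be a sum of local terms. We use linear coordinates $(x_1,x_2)$ in which $\LL=\Z^2$.

\paragraph{Cutting into small pieces:}
Fix finitely many rational polygons and a large integer $n$. Choose rational $t$ and $\delta\in(0,1/n)$ so that no corner has $x_1$ in any of the intervals $I_k=[t+\frac kn,t+\frac kn+\delta]$. Let $I_k'$ be the convex hull of $I_k\cup I_{k+1}$.

Let $P$ be one of the polygons. Each component of $P\cap\{x_1\in I_k\}$ is a trapezoid whose removal cuts $P$ into two parts. Adding the trapezoid to each part produces an admissible pair. We apply \eqref{additive} to one trapezoid after another and obtain
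\[
\Phi(NP)=\sum_k\Phi\big(N(P\cap\{x_1\in I_k'\})\big)-\sum_k\Phi\big(N(P\cap\{x_1\in I_k\})\big)+O(N^{-1/4}).
\]
Repeat this in the variable $x_2$, with intervals that avoid the corners of all the pieces. The result is
\begin{equation}\label{local}
\Phi(NP)=\sum_R\epsilon_R\,\Phi(N(P\cap R))+O(N^{-1/4}).
\end{equation}
Here $R$ runs over a $\Z^2$-periodic family of coordinate rectangles of diameter $O(1/n)$, with periodic signs $\epsilon_R=\pm1$. The family is the same for all the given polygons.

\paragraph{Counting the pieces:}
For a lattice polygon $P$ let $\mathbf d(P)$ be the finitely supported vector that lists its area, the total length of its sides with each normal $\nu$, and the number of its corners with each pair of normals $(\nu,\nu')$. We claim that, for finitely many lattice polygons $P_i$ and real numbers $\lambda_i$,
\begin{equation}\label{relation}
\sum_i\lambda_i\,\mathbf d(P_i)=0\quad\Longrightarrow\quad\sum_i\lambda_i\,\Phi(NP_i)=O(N^{-1/4}).
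\end{equation}
It suffices to show that, for $n$ large and each fixed $N$, the translates of one rectangle $R$ contribute to \eqref{local} a linear function of $\mathbf d(P)$, for $P$ among the $P_i$.

Pick $y_0\in R$ lying on no line through two lattice points. For $y\in y_0+\Z^2$ put $R_y=R+y-y_0$ and
\[
\Psi(S,y):=\Phi(N(S\cap R_y))-\Phi(NR)\,1_S(y).
\]
This vanishes unless $R_y$ meets $\partial S$, and it is invariant under simultaneous lattice translations of $S$ and $y$. We must consider $\sum_y1_P(y)$ and $\sum_y\Psi(P,y)$.

For the first sum, write $P$ as a signed sum of the trapezoids between its sides and a horizontal lattice line below it. For each trapezoid, the number of points $y$ minus the coordinate area does not depend on that line, because each unit square contains exactly one point. This difference is therefore invariant under lattice translations of the side, and it is additive when the side is divided at a lattice point. So it is proportional to the length of the side, with a factor that depends only on its direction.

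For the second sum, let $s=[z,z']$ be a side, and let $\Pi_s$ be the half-plane that agrees with $P$ along $s$. Let $Y_s$ be the set of $y$ whose orthogonal projection onto $\partial\Pi_s$ lies in $[z,z')$. By periodicity along $\partial\Pi_s$, the sum $\sum_{y\in Y_s}\Psi(\Pi_s,y)$ is proportional to the length of $s$, again with a factor that depends only on its direction. The difference
\[
\Psi(P,y)-\sum_s1_{Y_s}(y)\,\Psi(\Pi_s,y)
\]
vanishes unless $y$ is within $C\diam R$ of a corner. For $n$ large, only the two sides at that corner are then involved. The sum of the difference over such $y$ thus depends only on their normals. This proves \eqref{relation}.

\paragraph{Summing over scales:}
Fix a lattice polygon $P$, and let $Q_N$ be the polynomial of degree at most two with $Q_N(kN)=\Phi(kNP)$ for $k=1,2,3$. The vector $\mathbf d(kP)$ is a quadratic polynomial in $k$. Lagrange interpolation and \eqref{relation} therefore give, for every fixed integer $k\ge1$,
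\[
\Phi(kNP)=Q_N(kN)+O_k(N^{-1/4}).
\]
Apply this with $k$, $2k$ and $3k$. It shows that the coefficient of $t^j$ in $Q_{kN}(t)-Q_N(t)$ is $O_k(N^{-j-1/4})$.

Taking $k=2$, we see that $Q_{2^iN}$ converges as $i\to\infty$, and that the limit differs from $Q_N$ by $O(N^{-1/4})$ at $t=N$. Taking $k=N$ fixed, we see that $Q_{2^iN}-Q_{2^i}\to0$. So the limit is a polynomial $Q^P$ that does not depend on $N$, and
\[
\Phi(NP)=Q^P(N)+O(N^{-1/4}).
\]

This expansion determines $Q^P$, so $Q^{kP}(t)=Q^P(kt)$. By \eqref{relation}, $\sum\lambda_i\mathbf d(P_i)=0$ implies $\sum\lambda_iQ^{P_i}=0$. Hence there is a linear functional that takes the value $Q^P(1)$ at $\mathbf d(P)$ for every lattice polygon $P$. Call its coefficients $f$, $b(\nu)$ and $\kappa(\nu,\nu')$. Then
\[
Q^P(N)=Q^{NP}(1)=f|P|N^2+N\sum_jb(\nu_j)L_j+\sum_j\kappa(\nu_j,\nu_{j+1}).
\]
Subtracting $\frac14\log\det\Delta_{NP}$ and using \eqref{zeta} gives \eqref{expansion}.\qed

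\subsubsection{Proof of Theorem \ref{thm:holes}}\label{P-holes}
Join the boundary components of $P$ in a cycle by disjoint rational polygonal cross-cuts. They divide $P$ into two polygons. Adding to both a thin rational collar around each cut gives a separated pair $(A,B)$ with $A\cup B=P$, for which $A\cap B$ is a disjoint union of polygons.

By the second Griffiths inequality, $\partial^2\log Z/\partial J_e\partial J_{e'}\ge0$, and so $\Rc_N(A,B)\ge1$. Hence $\Rc(A,B)\ge1$, and Proposition~\ref{prop:conv} shows that \eqref{additive} holds with the extra term
\[
H(P):=\tfrac12\log\Rc(A,B)-\tfrac14\,\mu(A,B)
\]
on its right-hand side. Apply \eqref{local} to $A$, to $B$ and to the components of $A\cap B$. For $n$ large, each $R$ misses $A\setminus B$ or $B\setminus A$. The three terms belonging to $R$ then combine to $\Phi(N(P\cap R))$, so \eqref{local} holds for $P$ with $\Phi(NP)-H(P)$ on the left.

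One family of rectangles serves for any two choices of $(A,B)$, so $H(P)$ does not depend on that choice. By its definition it is then invariant under dilations and independent of $\Gamma$. Set $H=0$ on polygons without holes. The last two steps of Section~\ref{P-main} now apply unchanged to $\Phi-H$, on the class of all lattice polygons with or without holes.\qed

\subsection{Proofs for the lattice Green's function}\label{P-G}
\subsubsection{Setup}
Along each side, the predictor has to pass from the continuum boundary values to zero across a layer of bounded width. We construct this layer by a predictor--corrector argument in a half-plane. The boundary condition in \eqref{BVP} comes out of the two quadratic identities \eqref{energy} and \eqref{skew}. They play the part that the primitive of the square of the observable has in \cite{Smi,CS}.

\begin{lemma}\label{lem:layer}
Let $\Pi$ be a half-plane with inner normal $\nu$, whose boundary is parallel to some $p\in\LL\setminus\{0\}$, and let $\xi=\nu^{-1/2}$. There is a $p$-periodic function $X$, with $X(e)\in\tau_e^{-1/2}\R$, which vanishes off $E(\Pi)$ and satisfies
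\[
\K X(e)=0,\qquad |X(e)-\iota\xi(e)|\le C\exp\big(-\dist(e,\partial\Pi)/C\big)\qquad\text{for }e\in E(\Pi).
\]
The constant $C$ is the same for all translates of $\Pi$.
\end{lemma}
\begin{proof}
Write $E=E(\Pi)$. As $\Pi$ is translated, only finitely many sets $E$ occur modulo $\LL$, so the last assertion is automatic. All functions below are $p$-periodic, and sums and supports refer to one period. Lemma~\ref{lem:energy} holds in this setting with the same proof. For $u$ that is not square-summable, $\E(u)$ denotes the sum of the non-negative terms in the middle of \eqref{energy}.

\paragraph{Two flux identities:}
Suppose that $u$ vanishes far outside $\Pi$ and converges exponentially inside $\Pi$ to $\iota z$, for a constant $z\in\CC$. We claim that
\begin{equation}\label{flux}
\ip u{\K u}-\E(u)=-\frac{|p|}4\re(\nu z^2),\qquad \ip{u^\dagger}{\K u}=\frac{|p|}4\im(\nu z^2).
\end{equation}
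The left-hand sides are quadratic forms of finite range that vanish on finitely supported functions. They are therefore unchanged when an exponentially decaying function is added to $u$. So we may take $u=\iota(z1_\Pi)$. Only the edges $e$ with $o_e\notin\Pi$ and $t_e\in\Pi$, and their reversals, then contribute. By \eqref{Kiota}, the contributions of such a pair to the two forms are
\[
\tfrac12\ell_e^2\big(|\pr_{-e}z|^2-|\pr_ez|^2\big)=-\tfrac14\re(n_ez^2),\qquad
-\ell_e^2\;\overline{i\pr_{-e}z}\;\pr_ez=\tfrac14\im(n_ez^2).
\]
The corresponding sides $e^*$ form one period of the boundary of the union of the cells centred in $\Pi$. Hence $\sum n_e=|p|\nu$, which proves \eqref{flux}.

\paragraph{The corrector:}
Take $1_E\,\iota\xi$ as the predictor. Its residual $g:=-1_E\K(1_E\,\iota\xi)$ has finite support. Let $E_L$ consist of the edges of $E$ within distance $L$ of $\partial\Pi$. The energy is positive definite on functions supported on $E_L$, so there is such a function $Y_L$ with $\K Y_L=g$ on $E_L$. Since $Y_L$ vanishes off $E$, \eqref{energy} bounds its value at each edge by a multiple of $\E(Y_L)^{1/2}$, uniformly in $L$. Thus $\E(Y_L)=\ip{Y_L}g\lesssim\E(Y_L)^{1/2}$, and a subsequence converges pointwise. The limit $Y$ is supported on $E$ and solves $\K Y=g$ there. By Fatou's lemma,
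\begin{equation}\label{fatou}
\E(Y)\le\ip Yg=\ip Y{\K Y}.
\end{equation}

Let $q\in\LL$ point into $\Pi$. By \eqref{energy}, $Y(\cdot+q)-Y$ is square-summable, and far from the boundary it is annihilated by $\K$. On $p$-periodic functions, $\K$ is a square matrix of Laurent polynomials in the shift by $q$. Its determinant is not identically zero, because $\K$ is injective on finitely supported functions. Applying the adjugate matrix, we see that each component of $Y(\cdot+q)-Y$ eventually satisfies a non-trivial linear recurrence with constant coefficients. Being square-summable, it decays exponentially. So $Y$ converges exponentially to a $q$-periodic function. Since $\E(Y)<\infty$, this function is $\iota\xi'$ for a constant $\xi'$.

\paragraph{The boundary condition:}
By \eqref{flux} and \eqref{fatou}, $\re(\nu\xi'^2)\le0$. As $\nu\xi^2=1$, the number $z:=\xi+\xi'$ is not zero. The function $X:=1_E\,\iota\xi+Y$ converges to $\iota z$ and satisfies $\K X=0$ on $E$, and both $X$ and $X^\dagger$ are supported on $E$. So \eqref{flux} gives $\im(\nu z^2)=0$ and $\re(\nu z^2)\ge0$. Hence $z$ is a non-zero real multiple of $\xi$, and it remains to normalise $X$.
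\end{proof}

For the rest of the paper, $\Omega=NP$ and $E=E(\Omega)$. We shall use twice the trace inequality
\begin{equation}\label{trace}
\|W\|^2_{L^2(l)}\lesssim\|W\|\,\|\nabla W\|\qquad\text{for every line $l$ and every }W\in H^1(\CC).
\end{equation}

\subsubsection{Proof of Theorem \ref{thm:G}: existence and stability}
By \eqref{energy}, $\E$ is positive definite on $\Hc_E$, so $\K_E$ is invertible. Let $u\in\Hc_E$, let $F=Iu$, and let $\Theta$ be the supremum in \eqref{stab}. Testing with $u$ itself gives $\E(u)\le\Theta\|u\|_N$. We need a second test function to control $\|F\|$.

The support of $F$ lies in a disc of radius $O(N)$. Let $W$ be the Cauchy transform of $\bar F$, multiplied by a cut-off at scale $N$ that equals one on this disc. Then $\db W=\bar F$ on the disc, and $\|\nabla W\|+N^{-1}\|W\|\lesssim\|F\|$. Put $w=\Sc W$. Since $\ip{Iu}{\Dc W}=-\|F\|^2$, estimate \eqref{q1} gives
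\[
\ip u{\K w}=-\|F\|^2+O\big(\|F\|\,\E(u)^{1/2}\big).
\]
The Cauchy--Schwarz inequality for $\E$ and \eqref{q0} show that $|\ip u{\K w}+\ip w{\K u}|\lesssim\|F\|\,\E(u)^{1/2}$. Therefore
\begin{equation}\label{L2test}
\|F\|^2\le\ip w{\K u}+C\|F\|\,\E(u)^{1/2}.
\end{equation}

By \eqref{trace}, the $\ell^2$ norm of $w$ over the edges within any fixed distance of $\partial\Omega$ is $O(N^{1/2}\|F\|)$. It follows that $\|1_Ew\|_N\lesssim N^{1/2}\|F\|$. Off $E$, the function $\K u$ is supported on such edges, and $\|\K u\|^2\le2\E(u)$. Splitting $w$ into its parts on and off $E$, we find that
\[
\ip w{\K u}\lesssim N^{1/2}\|F\|\,\big(\Theta+\E(u)^{1/2}\big).
\]
With \eqref{L2test} this gives $N^{-1}\|F\|^2\lesssim\Theta^2+\E(u)$. Since $\|u\|^2\lesssim\|F\|^2+\E(u)$, we conclude that $\|u\|_N^2\lesssim\Theta^2+\Theta\|u\|_N$, which is \eqref{stab}.\qed

\subsubsection{Proof of Theorem \ref{thm:G}: error estimate}
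Let $\|g\|=1$ and $F=\hG_\Omega\, g$. We construct a predictor $\hat u\in\Hc_E$ such that
\begin{gather}
|\ip v{\K\hat u}-\ip{Iv}g|\lesssim N^\alpha\,\E(v)^{1/2}\qquad\text{for all }v\in\Hc_E,\label{residual}\\
\|I\hat u-F\|\lesssim N^{1/2+\alpha}.\label{close}
\end{gather}
By \eqref{stab} and \eqref{residual}, the corrector $\Gc_\Omega I^*g-\hat u$ then has energy norm $O(N^\alpha)$, and hence $\ell^2$ norm $O(N^{1/2+\alpha})$. Together with \eqref{close} this proves \eqref{Gerr}.

\paragraph{The predictor:}
For each side $s$ of $P$ take a thin rhombus with $s$ as its long diagonal. Choose it so thin that $P$ coincides with a half-plane in the rhombus of twice the width, and so that these wider rhombi do not overlap. Dilate by $N$, and let $\Pi_s$ be the resulting half-plane. Let $\chi_s$ be supported in the thin rhombus and equal to one on the rhombus of half its width, with $|\nabla\chi_s|\lesssim1/\rho$. Put $\chi_0=1-\sum_s\chi_s$.

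Let $\psi$ be a cut-off with bounded gradient that vanishes where $\rho\le\rho_0$ and equals one where $\rho\ge2\rho_0$. On $\Omega$ define $F_s=\psi\chi_sF$, for each side $s$ and for $s=0$. By Lemma~\ref{lem:cont},
\begin{equation}\label{pieces}
\|F_s\|\lesssim N,\qquad \|\nabla F_s\|+\|(1-\psi)F\|\lesssim N^\alpha .
\end{equation}

Extend $F_0$ by zero. For a side $s$, let $\xi$ and $X$ be given by Lemma~\ref{lem:layer} for $\Pi_s$, and write $F_s=(a+ia')\xi$ with $a$ and $a'$ real. The boundary condition says that $a'$ has zero trace on $s$. Extend $a$ across $s$ by even reflection, and $a'$ by zero. Then $F_s\in H^1(\CC)$ is supported in the thin rhombus, and \eqref{pieces} persists.

Fix the constant $\rho_0$ large enough for two things to hold. First, $\hat u_0:=\Sc F_0$ is supported on $E$. Second, $E$ and $E(\Pi_s)$ agree on all edges incident to a vertex whose cell meets $\supp F_s$. Regarding $a$ and $a'$ as functions on the vertices through their cell averages, we define
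\begin{equation}\label{predictor}
\hat u_s:=aX+1_E\,a'\iota(i\xi)=\Sc F_s+a\,(X-\iota\xi)-(1-1_E)\,a'\iota(i\xi).
\end{equation}
The first expression shows that $\hat u_s\in\Hc_E$. The predictor is $\hat u:=\hat u_0+\sum_s\hat u_s$.

\paragraph{The residual:}
Let $v\in\Hc_E$. We treat the three terms on the right of \eqref{predictor} in turn, counting $\hat u_0$ with the first.

By \eqref{q1} and \eqref{pieces}, we may replace $\ip v{\K\Sc F_s}$ by $\ip{Iv}{\Dc F_s}$, at the cost of an error $O(N^\alpha\E(v)^{1/2})$. The function $\Dc F_0+\sum_s\Dc F_s-g$ has $L^2$ norm $O(N^\alpha)$ and vanishes on $\Omega\cap\{\rho\ge2\rho_0\}$. On the rest of the support of $Iv$ we have $d\lesssim1$. By Lemma~\ref{lem:hardy}, its scalar product with $Iv$ is therefore $O(N^\alpha\E(v)^{1/2})$.

For the second term put $Y=X-\iota\xi$. By \eqref{Kiota} and Lemma~\ref{lem:layer}, $\K Y=0$ on $E(\Pi_s)$. So \eqref{comm} gives $\K(aY)(e)=-D_ea\,\Lambda Y(e)$ for $e\in E$. Where $D_ea\neq0$, the exponential decay of $Y$ implies $|\Lambda Y(e)|\lesssim1/d$. Hence
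\[
|\ip v{\K(aY)}|\lesssim\|\nabla F_s\|\,\|v/d\|\lesssim N^\alpha\,\E(v)^{1/2}.
\]

The third term is supported within a bounded distance of $s$. Its $\ell^2$ norm is $O(\|\nabla F_s\|)$, by the Poincar\'e inequality in a strip, because $a'$ vanishes outside $\Pi_s$. Lemma~\ref{lem:hardy} again bounds its contribution by $CN^\alpha\E(v)^{1/2}$. This proves \eqref{residual}.

\paragraph{Distance to the continuum solution:}
By \eqref{predictor}, \eqref{q0} and Lemma~\ref{lem:layer},
\[
\|I\hat u_s-1_\Omega F_s\|\lesssim\|\nabla F_s\|+\big\|e^{-\dist(\cdot,\partial\Pi_s)/C}F_s\big\|,
\]
and for $s=0$ the last term is absent. We integrate \eqref{trace} over the lines parallel to $s$ and use \eqref{pieces}. This bounds the last term by $CN^{(1+\alpha)/2}$. Summing over $s$ and adding $\|(1-\psi)F\|$ gives \eqref{close}, which completes the proof.\qed

\end{document}
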